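\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\bw}{\mathbf w}
\newcommand{\A}{\mathfrak A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} (\emph{#2})}

\begin{document}

\title[Pure point spectrum]{Pure point spectrum for Schr\"odinger operators in dimensions $d\geq 2$. Almost Coulomb decay.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\geq 2$ we construct a smooth potential which is $O(|x|^{-\gamma})$ for all $\gamma<1$, and whose Schr\"odinger operator has a complete system of rapidly decaying eigenfunctions. Thus no decay exponent below the Coulomb one guarantees any continuous spectrum.
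\end{abstract}

\maketitle

\section{Introduction}

Let $V:\R^d\to\R$ be a potential obeying the pointwise bound
\begin{equation}\label{decay}
|V(x)|\leq C_\gamma\la x\ra^{-\gamma},\qquad \gamma>0,
\end{equation}
and consider the Schr\"odinger operator
\[
H=-\Delta+V
\]
on $L^2(\R^d)$. Its essential spectrum is $[0,\infty)$. In the \emph{short range} case $\gamma>1$ the positive spectrum is purely absolutely continuous, see \cite{Ag,Ka}. At the opposite extreme lies \emph{localization}, where the eigenfunctions of $H$ are complete and no state escapes to infinity. The question we address is how fast a potential may decay and still cause localization. On the line the critical exponent is $\frac12$. We show that in all higher dimensions it is $1$.

\begin{theorem}\label{t:main}
Let $d\geq 2$. There is a smooth real potential $V$, satisfying \eqref{decay} for every $\gamma<1$, such that the operators
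\[
H_\beta=-\Delta+V+\beta e^{-2|x|^2},\qquad\beta\in\R,
\]
have the following properties.

a) For almost every $\beta$, the space $L^2(\R^d)$ has an orthonormal basis of eigenfunctions of $H_\beta$. Each of them satisfies $\la x\ra^Mu\in L^2$ for all $M$.

b) There is a set of Hausdorff dimension zero which carries the continuous part of every spectral measure of $H_\beta$, for every $\beta$.
\end{theorem}

The potentials in part (a) belong to $L^p$ for all $p>d$, and their eigenvalues are dense in $[0,\infty)$. We make no claim about the endpoint $\gamma=1$.

We next review the history of the problem. In one dimension, embedded eigenvalues go back to von Neumann and Wigner \cite{NW}. Naboko \cite{Na} showed that they can be dense as soon as the decay is slower than $|x|^{-1}$. Nevertheless the absolutely continuous spectrum fills $[0,\infty)$ when $\gamma>\frac12$, by Christ--Kiselev \cite{CK} and Remling \cite{Re}. Deift and Killip \cite{DK} extended this to $V\in L^2$. For $\gamma<\frac12$, random potentials give localization, see \cite{KU}.

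In higher dimensions Simon \cite[Problem 8]{Si} conjectured that the absolutely continuous spectrum is preserved whenever
\begin{equation}\label{simon}
\int |V(x)|^2\la x\ra^{1-d}\,dx<\infty .
\end{equation}
This covers \eqref{decay} with $\gamma>\frac12$. Positive results were obtained under further assumptions of oscillation or regularity \cite{De,LNS,Pe}, and for random potentials on the lattice \cite{Bo}; see the survey \cite{DeK}.

The closest work to ours is the recent paper of Becker and Yang \cite{BY}, which disproves Simon's conjecture. They show that even a weighted $L^2$ condition stronger than \eqref{simon} is compatible with pure point spectrum. Their planar example, like ours, is a sum of pieces supported in separated annuli. An integral condition allows the potential to be comparatively large on a thin set. In Theorem~\ref{t:main} its height is restricted at every point, with the optimal range of exponents.

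Our potential is a sum of \emph{mirrors}, each of which encloses the previous ones. The difficulty is that a mirror must work for a whole interval of energies. A grating of height about $r^{-1}$ which oscillates along the direction of propagation reflects only an energy window of width about $r^{-1}$. We use instead gratings which oscillate \emph{across} the direction of propagation. Their resonance condition involves the transverse momentum and not the energy.

A mirror has two parts. In the first, a weak angular grating opens a gap in the spectrum of the angular operator. As the radius grows this grating deforms into a row of isolated wells, and the gap never closes. Every wave coming from the interior is thereby distributed among the ground states of the wells.

In the second part each well is continued as a Bragg waveguide, which locks the transverse momentum at a small value. The lines of its grating converge to a very distant point. Near that point the transverse momentum increases until it exhausts the energy, and the wave turns back.

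Several of the tools are classical. Potentials are obtained from prescribed solutions as in \cite{NW}. Bragg waveguides were introduced in optics by Yeh and Yariv \cite{YY}, and their transverse mode is a relative of the domain wall states of \cite{FLW}. The almost invariant projection in Section~\ref{s:proj} follows the method of Nenciu \cite{Ne} and Martinez--Sordoni \cite{MS}. The passage from barriers to point spectrum follows Kirsch--Molchanov--Pastur \cite{KMP}, Simon--Wolff \cite{SW} and Howland \cite{Ho}.

\section{Technical preliminaries}

\subsection{Axial symmetry}

Write $x=(x_1,x')$. All our potentials are \emph{axially symmetric}, that is, they depend only on $x_1$ and $x_2:=|x'|$. Fix an orthonormal basis of spherical harmonics $Y$ on $S^{d-2}$. If $d=2$ it consists of an even and an odd function, of degrees $0$ and $1$. Then $L^2(\R^d)$ is the orthogonal sum of the invariant subspaces $\mathcal H_Y$ of functions
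\[
x_2^{-\frac{d-2}2}\,w(x_1,x_2)\,Y(x'/|x'|).
\]
We identify such a function with $w\in L^2(\R\times\R_+)$. On $\mathcal H_Y$ we have
\[
H=-\partial_1^2-\partial_2^2+\frac b{x_2^2}+V,\qquad b=\nu^2-\frac14,\qquad \nu=\deg Y+\frac{d-3}2 .
\]
We call $\nu$ the \emph{index} of $Y$. In polar coordinates $x_1+ix_2=re^{i\theta}$, with $\bw=r^{1/2}w$, this reads
\begin{equation}\label{polar}
r^{1/2}Hw=\Big(-\partial_r^2+\frac{h_0-\frac14}{r^2}+V\Big)\bw,\qquad h_0=-\partial_\theta^2+\frac b{\sin^2\theta}.
\end{equation}

The operator $h_0\geq0$ on $L^2(0,\pi)$ is the corresponding part of $-\Delta_{S^{d-1}}+\frac{(d-2)^2}4$. Its eigenvalues are $(\nu+\frac12+j)^2$, $j\geq0$. They are simple, and the eigenfunctions are alternately even and odd about $\frac\pi2$. For $\nu\geq0$ it is the Friedrichs realization, which selects the behaviour $\theta^{\nu+1/2}$ at $\theta=0$. In the remaining case $\nu=-\frac12$ it is the Neumann Laplacian.

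\subsection{Parameters and conventions}

A mirror depends on an index $\nu$, an integer $B\geq100$ and a large inner radius $L$. The energy $E$ ranges over $[B^{-1},B]$. We set
\begin{equation}\label{param}
\Lambda=L^{1/B},\qquad r_1=N^2\Lambda^{-9},\qquad c=\frac{\Lambda N}{r_1},\qquad \rho=L^B,
\end{equation}
where $N\in[\Lambda L,\Lambda L+2]$ is chosen in Lemma~\ref{l:free}. Thus
\[
L\ll r_1\ll\rho,\qquad c\approx \Lambda^9L^{-1},\qquad c^2r_1=\Lambda^{11}.
\]

A quantity is \emph{moderate} if it is $O(L^C)$ with $C=C(B,\nu)$. Two of our constructions are iterative. A quantity is \emph{negligible} if, for any prescribed $M$, it is $O(L^{-M})$ once sufficiently many iterations are performed. The number of iterations is independent of $L$, and the potential does not depend on it. Implicit constants may depend on $B$, $\nu$ and on the numbers of iterations and derivatives, but never on $L$ or $E$.

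\subsection{Two standard facts}

\begin{lem}\label{l:ode}
Let $a\in\R$ satisfy $|a|\leq\frac12Er^2$ on an interval $I\subset(0,\infty)$. If $f''+(E-ar^{-2})f=g$ on $I$, then for all $r,r'\in I$
\[
|f(r)|+|f'(r)|\lesssim|f(r')|+|f'(r')|+\|g\|_{L^1(I)} .
\]
\end{lem}

\begin{proof}
Apply Gronwall's inequality to $|f'|^2+(E-ar^{-2})|f|^2$, using $\int_I|a|r^{-3}dr\lesssim1$.
\end{proof}

The second fact is spectral averaging, see \cite[Section 4]{CH}. Let $H$ be self-adjoint, $G\geq0$ bounded, and $S\subset\R$ a Borel set of Lebesgue measure zero. Then for each vector $g$
\begin{equation}\label{average}
1_S(H+\beta G^2)\,Gg=0\qquad\text{for almost every }\beta\in\R .
\end{equation}

\section{The mirrors; statement and use of the main estimate}

Denote by $H^R$ the Dirichlet realization of $H$ in the ball $\{|x|<R\}$.

\begin{theorem}[Mirrors]\label{t:mirror}
Fix an index $\nu$ and an integer $B\geq100$. For $L\geq L_0(B,\nu)$ there is a smooth, real, axially symmetric potential $U$ with
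\[
\operatorname{supp}U\subset\{L\leq|x|\leq L^B\},\qquad |U(x)|\leq|x|^{-1+14/B},
\]
which has the following property. Put $R=2L^B$. Let $V$ be any bounded, real, axially symmetric potential equal to $U$ for $L\leq|x|\leq R$. Let $E\in[B^{-1},B]$ satisfy
\begin{equation}\label{nonres}
\dist(E,\spec H^R)\geq R^{-B}.
\end{equation}
If $Y$ has index $\nu$ and $f\in\mathcal H_Y$ is supported in $\{|x|\leq L\}$, then there is $u\in\mathcal H_Y\cap H^2(\R^d)$, compactly supported in $\{|x|<R\}$, such that
\begin{equation}\label{mirror-est}
\|u\|\leq2R^B\|f\|,\qquad\|(H-E)u-f\|\leq R^{-B^B}\|f\| .
\end{equation}
\end{theorem}

Its proof occupies Sections~\ref{s:gap}--\ref{s:end}. Each mirror is tuned to a single index. Its accuracy is so high, however, that it suffices to serve each index along an arithmetic progression of mirrors.

\begin{proof}[Proof that Theorem~\ref{t:mirror} implies Theorem~\ref{t:main}]
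Throughout the proof $G=e^{-|x|^2}$.

\step{1}{The potential}
Let $\nu_1,\nu_2,\dots$ list all the indices, with repetitions if $d=2$. Choose $L_*(B)\geq\max_{q\leq B}L_0(B,\nu_q)$ so large that $e^{-L^2}\leq(2L^B)^{-B^B}$ for $L\geq L_*(B)$. Starting from $B_1=100$ and $L_1=L_*(100)$, put
\[
L_{n+1}=R_n=2L_n^{B_n},\qquad
B_{n+1}=\begin{cases}B_n+1,& L_{n+1}\geq L_*(B_n+1),\\ B_n,&\text{otherwise.}\end{cases}
\]
Then $L_n\geq L_*(B_n)$ and $B_n\to\infty$.

Write $n$ as $2^{q-1}$ times an odd number. Let $U_n$ be the mirror with parameters $B_n,L_n$, and with index $\nu_q$ if $q\leq B_n$ and $\nu_1$ otherwise. The supports of the $U_n$ are disjoint. Hence $V=\sum U_n$ is smooth, $|V|\leq1$, and \eqref{decay} holds for all $\gamma<1$.

\step{2}{The exceptional energies}
Let $\mathcal Z$ be the set of $E>0$ such that $\dist(E,\spec H^{R_n})<R_n^{-B_n}$ for infinitely many $n$. In a fixed bounded interval $H^{R_n}$ has $O(R_n^d)$ eigenvalues. Since $\sum_nR_n^{d-sB_n}<\infty$ for every $s>0$, the set $\mathcal Z$ has Hausdorff dimension zero.

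\step{3}{Solvability}
Fix $Y$, of index $\nu_q$, and $E\in(0,\infty)\setminus\mathcal Z$. We claim that for each $g\in\mathcal H_Y$ there is $u\in\mathcal H_Y\cap H^2$ with
\begin{equation}\label{solve}
(H-E)u=Gg,\qquad\la x\ra^Mu\in L^2\ \text{ for all }M .
\end{equation}

Assume $\|g\|=1$. Let $n$ run over the odd multiples of $2^{q-1}$, starting from a large one $n_0$, so that Theorem~\ref{t:mirror} applies to $U_n$, $Y$ and $E$. Write $n'=n+2^q$, and set $f_{n_0}=1_{|x|\leq L_{n_0}}Gg$. Given $f_n$ supported in $\{|x|\leq L_n\}$, let $u_n$ be provided by Theorem~\ref{t:mirror}, and put
\[
f_{n'}=f_n-(H-E)u_n+1_{L_n<|x|\leq L_{n'}}Gg .
\]
By induction $\|f_n\|\leq1$, and
\[
\|f_{n'}\|\leq2R_n^{-B_n^{B_n}},\qquad\|u_{n'}\|\leq4R_{n'}^{B_{n'}}R_n^{-B_n^{B_n}} .
\]

We have $B_{n'}\leq B_n+2^q$ and $\log R_{n'}\leq(B_n+2^q+1)^{2^q}\log R_n$. For fixed $q$ these factors are polynomial in $B_n$. It follows that $u=\sum u_n$ converges in $L^2$ with every polynomial weight. Applying $H-E$ to the partial sums gives $1_{|x|\leq L_{n'}}Gg-f_{n'}$, which tends to $Gg$. As $H$ is closed, \eqref{solve} follows.

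\step{4}{Proof of part (b)}
Suppose in addition that $E$ is an eigenvalue of neither $H$ nor $H_\beta$. By \eqref{solve} and the closed graph theorem, $T=(H-E)^{-1}G$ is bounded from $\mathcal H_Y$ to $H^2$. Hence $GT$ is compact. The identity
\[
(H_\beta-E)T=G(1+\beta GT)
\]
shows that $1+\beta GT$ is injective, and therefore invertible. Thus $Gg$ lies in the range of $H_\beta-E$, and its spectral measure $\mu$ for $H_\beta$ satisfies
\begin{equation}\label{sw}
\int\frac{d\mu(x)}{(x-E)^2}<\infty .
\end{equation}

The set of all $E$ satisfying \eqref{sw} is $\mu$-null. Indeed, where the integral is at most $C$ we have $\mu([E-\epsilon,E+\epsilon])\leq C\epsilon^2$, and any bounded part of that set is covered by $O(\epsilon^{-1})$ such intervals.

The excluded eigenvalues form a countable set, and the negative spectrum is discrete. Hence the continuous part of $\mu$ is carried by $\mathcal Z$. The vectors $Gg$ span a dense subspace as $g$ and $Y$ vary, so (b) is proved.

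\step{5}{Proof of part (a)}
Let $S$ be the union of $\mathcal Z$, $\{0\}$ and the eigenvalues of $H$. Applying \eqref{average} to a countable dense set of $g$, we obtain $1_S(H_\beta)=0$ for almost every $\beta$. For such $\beta$ the spectrum is pure point by (b).

Choose an eigenbasis in each $\mathcal H_Y$. An eigenfunction $u$ with eigenvalue $E>0$ has $E\notin S$, and it solves $(H-E)u=G(-\beta Gu)$. Since $H-E$ is injective, $u$ is the rapidly decaying solution given by \eqref{solve}. Eigenfunctions with $E<0$ decay exponentially, because $E$ lies below the essential spectrum.
\end{proof}

\section{Opening a gap in the angular spectrum}\label{s:gap}

In the variable $\tau=N\theta\in(0,N\pi)$, the equation $h_0\phi=N^2\phi$ becomes
\begin{equation}\label{ang}
-\phi''+\frac b{N^2\sin^2(\tau/N)}\,\phi=\phi .
\end{equation}

\begin{lem}[Free solutions]\label{l:free}
There are $N\in[\Lambda L,\Lambda L+2]$ and real solutions $\phi_-,\phi_+$ of \eqref{ang}, satisfying the boundary condition at $0$ and at $N\pi$ respectively, such that the following hold for some $\delta=\delta(\nu)>0$.

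a) Their Wronskian has size $\approx1$, and $|\phi_-(\tau)\phi_+(\tau')|\lesssim1$ for $\tau\leq\tau'$.

b) We have $|\phi_\pm|+|\phi_\pm'|\approx1$ on $[\delta,N\pi-\delta]$, and $|\phi_-|\lesssim1$ on $(0,\delta]$.

c) The zeros $\tau_1<\dots<\tau_J$ of $\phi_-$ cut $(0,N\pi)$ into intervals with lengths between $5\delta$ and $\delta^{-1}$, and $|\phi_-|\approx|\tau-\tau_i|$ for $|\tau-\tau_i|\leq2\delta$. The operator $h_0$ has exactly $J$ eigenvalues below $N^2$.
\end{lem}

\begin{proof}
If $\nu=-\frac12$, take $N\in\mathbb N+\frac34$, $\phi_-=\cos\tau$ and $\phi_+=\cos(N\pi-\tau)$. All the claims are then explicit.

Let $\nu\geq0$. Take the Frobenius solution $\phi_-=\tau^{\nu+1/2}(1+O(\tau^2))$, whose expansion is uniform in $N$, and put $\phi_+(\tau)=\phi_-(N\pi-\tau)$. At any fixed distance from the endpoints, the potential in \eqref{ang} is bounded in $L^1\cap L^\infty$ uniformly in $N$. Gronwall's inequality gives (b). The equation for the Pr\"ufer angle shows that consecutive zeros in that region are at distance $\approx1$.

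As $N^2$ passes through consecutive eigenvalues, $\phi_-$ and $\phi_-'$ vanish in turn at the midpoint. Hence we may choose $N$ so that $|\phi_-|=|\phi_-'|$ there. The Wronskian $\mathcal W$ then has size $2|\phi_-\phi_-'|\approx1$.

Fix a small $\delta_0$. On $(0,\delta_0]$ we have
\[
\frac{\phi_+}{\phi_-}(\tau)=O(1)-\mathcal W\int_\tau^{\delta_0}\phi_-^{-2},\qquad\phi_-^{-2}\approx\tau^{-2\nu-1}.
\]
The integral diverges uniformly as $\tau\to0$. Therefore $\phi_+$ has no zero in a fixed neighbourhood of $0$. The same formula gives the product bound in (a) near $0$. The other endpoint is symmetric.

The rest of (a) and (c) follows from (b) after decreasing $\delta$, except for the count of eigenvalues. That is Sturm's oscillation theorem for the Friedrichs realization, see \cite{We}.
\end{proof}

\begin{prop}[A deformation with a gap]\label{p:gap}
There are real potentials $v_t=tv^{(1)}+t^2v^{(2)}\in C_c^\infty(0,\pi)$, with $\|v^{(1)}\|_\infty+\|v^{(2)}\|_\infty\lesssim N^2\Lambda^4$, such that:

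a) For $0<t\leq1$ the operator $h_0+v_t$ has exactly $J$ eigenvalues below $N^2$, and
\begin{equation}\label{gap}
\dist\big(N^2,\spec(h_0+v_t)\big)\gtrsim N^2\Lambda^{-2}t .
\end{equation}

b) There are angles $\theta_1,\dots,\theta_J$, at distance $\gtrsim N^{-1}$ from each other and from $0$ and $\pi$, such that
\begin{equation}\label{well}
\frac b{\sin^2\theta}+v_1=N^2\big(1+\Lambda^2(z^2-2)\big)\qquad\text{for }\ z=\Lambda N(\theta-\theta_i),\quad|z|\leq2\Lambda^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
We prescribe an exponentially growing solution with the same zeros as $\phi_-$.

\step{1}{The exponent}
Let $D$ be the parabolic cylinder function which solves $D''=(z^2-2)D$ and decays at $-\infty$. The number $2$ lies strictly between the first two eigenvalues of the harmonic oscillator. Hence $D$ has exactly one zero $z_0$ and grows at $+\infty$. At both ends $D'/D=|z|+O(|z|^{-1})$, and the Riccati equation gives $(D'/D)'=O(1)$ there.

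For $|\tau-\tau_i|\leq2\delta$ put
\[
\gamma_i(\tau)=\frac d{d\tau}\log\Big|\frac{D(z_0+\Lambda(\tau-\tau_i))}{\phi_-(\tau)}\Big| .
\]
This function is smooth. It vanishes at $\tau_i$, because $D''(z_0)=0=\phi_-''(\tau_i)$. Dividing numerator and denominator by $\tau-\tau_i$, we find
\begin{equation}\label{gamma}
\gamma_i=\Lambda^2|\tau-\tau_i|+O(\Lambda),\qquad|\gamma_i'|\lesssim\Lambda^2 .
\end{equation}

Let $0\leq\chi\leq1$ be a smooth cutoff, equal to $1$ on $[-\delta,\delta]$ and supported in $(-2\delta,2\delta)$. Define $\Gamma$ by
\[
\Gamma'=\sum_i\chi(\tau-\tau_i)\gamma_i .
\]
Then $|\Gamma'|+|\Gamma''|+|\Gamma'/\phi_-|\lesssim\Lambda^2$. By \eqref{gamma} each summand has integral $\gtrsim\Lambda^2$, while its negative part has integral $O(1)$. The gaps between the zeros are bounded, so
\begin{equation}\label{growth}
\Gamma(\tau')-\Gamma(\tau)\geq\tau'-\tau-C,\qquad\tau\leq\tau' .
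\end{equation}

\step{2}{The potentials}
Set
\[
v_t=N^2\Big(2t\Gamma'\frac{\phi_-'}{\phi_-}+t\Gamma''+t^2(\Gamma')^2\Big).
\]
The required bounds hold, and $\Phi_-=\phi_-e^{t\Gamma}$ solves $(h_0+v_t)\Phi_-=N^2\Phi_-$. For $t=1$ and $|\tau-\tau_i|\leq\delta$, the function $\Phi_-$ is a multiple of $D(z_0+\Lambda(\tau-\tau_i))$. This gives \eqref{well}, with $\theta_i=(\tau_i-z_0/\Lambda)/N$.

\step{3}{The Green function}
Define
\[
\Phi_+=\phi_+e^{-t\Gamma}-\phi_-e^{t\Gamma}\int_\tau^{N\pi}2t\,\frac{\Gamma'}{\phi_-}\,\phi_+e^{-2t\Gamma} .
\]
Differentiation gives $(\Phi_+/\Phi_-)'=\mathcal W\Phi_-^{-2}$. Thus $\Phi_+$ is a second solution, and the Wronskian is still $\mathcal W$. Since $\Gamma'$ vanishes near the endpoints, $\Phi_\pm$ satisfy the respective boundary conditions. In particular $N^2$ is not an eigenvalue for any $t\in[0,1]$, so the number of eigenvalues below it is always $J$.

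By \eqref{growth} the integral is $O(\Lambda^2e^{-2t\Gamma(\tau)})$, and it vanishes for $\tau\geq N\pi-\delta$. Lemma~\ref{l:free} and \eqref{growth} now yield
\[
|\Phi_-(\tau)\Phi_+(\tau')|\lesssim\Lambda^2e^{-t(\tau'-\tau)},\qquad\tau\leq\tau' .
\]
By Schur's test the inverse of $N^{-2}(h_0+v_t)-1$ has norm $O(\Lambda^2/t)$. This is \eqref{gap}.
\end{proof}

\section{Decoupling along the gap}\label{s:proj}

Choose a smooth function $t:[L,3r_1]\to(0,1]$ which is constant on $[L,6L]$, equals $1$ for $r\geq r_1$, and satisfies
\[
t\approx r/r_1,\qquad|(r\partial_r)^at|\lesssim t .
\]
Put $v=v_{t(r)}$ and $h(r)=h_0+v$. With $g=\Lambda^7r$, Proposition~\ref{p:gap} gives
\begin{equation}\label{hbounds}
\dist(N^2,\spec h(r))\gtrsim g,\qquad\|(r\partial_r)^av\|_\infty\lesssim\Lambda^{13}r=\Lambda^6g .
\end{equation}
Let $P(r)$ be the spectral projection of $h(r)$ below $N^2$. By \eqref{polar}, for $V=r^{-2}v$ the equation $(H-E)w=0$ reads $\cL\bw=0$, where
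\[
\cL=h(r)-\tfrac14-r^2(\partial_r^2+E).
\]

By a \emph{symbol} we mean a family of operators $A(r)$ which is smooth in the operator norms of both $L^2(0,\pi)$ and the domain of $h_0$, and which obeys
\[
\|(r\partial_r)^aA\|_{L^2\to L^2}\lesssim\Lambda^{6a},\qquad a\geq0 .
\]
Let $\A$ be the algebra of finite sums $\sum A_a(r)\partial_r^a$ whose coefficients are symbols.

\begin{prop}[Almost invariant projection]\label{p:proj}
For every $n\geq1$ there is $\Pi\in\A$ with $[\cL,\Pi]\in\Lambda^{-n}g\A$, such that $\Pi=P$ for $r\leq6L$ and for $r\geq r_1$.
\end{prop}

\begin{proof}
\step{1}{Commutator equations}
Let $\mathsf R(\eta)=(h-N^2-i\eta)^{-1}$, $\eta\in\R$. By \eqref{hbounds},
\[
\|(r\partial_r)^a\mathsf R(\eta)\|\lesssim\Lambda^{6a}(g+|\eta|)^{-1}.
\]
Hence, if $A$ is a symbol, then so is $g\,\mathcal I(A)$, where
\[
\mathcal I(A)=\frac1{2\pi}\int_\R\mathsf R(\eta)A\,\mathsf R(\eta)\,d\eta .
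\]
Since $\partial_rP=\mathcal I(\partial_rv)$, the projection $P$ is a symbol.

In an eigenbasis of $h$, the map $\mathcal I$ multiplies the entry between the eigenvalues $\mu,\mu'$ by $-|\mu-\mu'|^{-1}$ if they lie on opposite sides of $N^2$, and by $0$ otherwise. Thus $X=(1-2P)\mathcal I(A)$ satisfies
\begin{equation}\label{sylv}
[h,X]=-PA(1-P)-(1-P)AP,\qquad PX+XP=X .
\end{equation}

Next let $X=\sum X_a\partial_r^a$ be any element of $\A$. We claim that
\begin{equation}\label{calc}
[\cL,X]-\sum[h,X_a]\partial_r^a\in\Lambda^{-1}g\A,\qquad XP-\sum X_aP\,\partial_r^a\in\Lambda^{-1}\A .
\end{equation}
The terms in the first expression come from $r^2X_a'$, $r^2X_a''$, $[r^2,\partial_r^a]$ and $[v,\partial_r^a]$. Their sizes are $\Lambda^6r$, $\Lambda^{12}$, $r$ and $\Lambda^{13}$, all of which are at most $\Lambda^6r=\Lambda^{-1}g$. Every term in the second expression contains a derivative of $P$, of size $\Lambda^6/r\leq\Lambda^{-1}$.

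\step{2}{The iteration}
Suppose that for some $\epsilon\leq\Lambda^{-1}$ we have
\begin{equation}\label{hyp}
\Pi-P\in\Lambda^{-1}\A,\qquad Q:=\Pi^2-\Pi\in\epsilon\A,\qquad[\cL,\Pi]\in\epsilon g\A .
\end{equation}
By \eqref{calc} this holds for $\Pi=P$ and $\epsilon=\Lambda^{-1}$. We improve $\epsilon$ to $\epsilon/\Lambda$.

Set $\Pi_1=\Pi+(1-2\Pi)Q=3\Pi^2-2\Pi^3$. Then
\[
\Pi_1^2-\Pi_1=Q^2(4Q-3)\in\epsilon^2\A .
\]
By the Leibniz rule, both $[\cL,Q]$ and $C:=[\cL,\Pi_1]$ belong to $\epsilon g\A$. Commuting the last identity with $\cL$ gives
\[
C\Pi_1+\Pi_1C-C\in\epsilon^2g\A .
\]

Write $C=\sum C_a\partial_r^a$. By \eqref{calc} and \eqref{hyp}, each $C_aP+PC_a-C_a$ is $\epsilon\Lambda^{-1}g$ times a symbol. The same is then true of the diagonal blocks $PC_aP$ and $(1-P)C_a(1-P)$.

Let $X_a$ solve \eqref{sylv} with $A=C_a$, and put $X=\sum X_a\partial_r^a\in\epsilon\A$. Using \eqref{calc} again, we obtain
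\[
[\cL,\Pi_1+X]\in\epsilon\Lambda^{-1}g\A,\qquad\Pi_1X+X\Pi_1-X+X^2\in\epsilon\Lambda^{-1}\A .
\]
Therefore $\Pi_1+X$ satisfies \eqref{hyp} with $\epsilon/\Lambda$.

All these operations are local in $r$. On an interval where $t$ is constant we have $Q=C=0$ at every stage, so $\Pi=P$ there.
\end{proof}

\section{Tapered Bragg waveguides}\label{s:guide}

In this section $\Delta$ is the Laplacian of $\R^2=\mathbb C$, and the guide runs along the positive real axis. We write $z=\Lambda N\theta$. Fix an even cutoff $\zeta_0$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

\begin{prop}[A reflecting guide]\label{p:guide}
There are a region
\[
\Omega\subset\{r_1\leq r\leq\rho,\ |\theta|\lesssim\Lambda^{-1/2}N^{-1}\},
\]
a smooth cutoff $0\leq\zeta\leq1$ on $\{r\geq r_1\}$, supported in $\Omega$ and with moderate first and second derivatives, and a smooth real potential $\cV$ on $\Omega$ with $|\cV|\lesssim r^{-1+13/B}$, such that:

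a) For $r\leq\frac52r_1$ we have $\zeta=\zeta_0(\Lambda^{-1/2}z)$ and $\cV=r^{-2}N^2(1+\Lambda^2(z^2-2))$.

b) For each $E\in[B^{-1},B]$ there is a real function $\Psi$ on $\Omega$ such that $(-\Delta+\cV-E)\Psi$ is negligible, and $\Psi,\nabla\Psi$ are negligible where $\zeta\neq1$. For $r\leq2r_1$,
\[
\Psi=r^{-1/2}\psi(r)e^{-z^2/2},\qquad\psi(r_1)^2+\psi'(r_1)^2=1 .
\]
\end{prop}

\begin{proof}
\step{1}{Coordinates}
Let $\sigma$ be a fixed smooth nondecreasing function of $s/r_1$, equal to $0$ for $s\leq3r_1$ and to $1$ for $s\geq4r_1$. For $r_1\leq s<\rho$ we use the chart
\[
X(s,y)=(1-\sigma)\,se^{iy/r_1}+\sigma\,\big(\rho-(\rho-s)e^{-iy/\rho}\big).
\]
It passes from polar coordinates about $0$ to polar coordinates about the point $\rho$. We have $X=s+O(|y|)$ and $\partial_yX(s,0)=ip(s)$, where
\[
p=(1-\sigma)\frac s{r_1}+\sigma\Big(1-\frac s\rho\Big).
\]
Thus $X$ is a diffeomorphism where $|y|/s$ is small. In these coordinates
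\[
\Delta=\partial_s^2+\frac{p'}p\partial_s+p^{-2}\partial_y^2+\mathcal E,
\]
and $\mathcal E=0$ unless $3r_1\leq s\leq4r_1$. On that interval the symmetry $X(s,-y)=\overline{X(s,y)}$ gives
\begin{equation}\label{err}
\mathcal E=\frac{y^2}{r_1^2}\big(a_1\partial_s^2+a_2\partial_y^2\big)+\frac1{r_1}\big(a_3\,y\partial_y+a_4\big)\partial_s+\frac{a_5}{r_1^2}\,y\partial_y .
\end{equation}
Here the $a_j$ are uniformly smooth functions of $(s/r_1,y/r_1)$, even in $y$. We extend them to all $y\in\R$ by cutting them off where $|y|/r_1$ exceeds a small constant.

\step{2}{The transverse mode}
Choose a width $W(s)$ which equals $c^{-1}$ for $s\leq4r_1$, is constant for $s\geq\rho/4$, and satisfies
\[
W\approx\frac s{cr_1},\qquad|(s\partial_s)^aW|\lesssim W .
\]
Note that $cW\gtrsim1$ and $c/W\approx\Lambda^{11}/s$. With $\kappa=\sigma c$, set
\[
\Theta=W^{-2}\int_0^y\eta\cos^2(\kappa\eta)\,d\eta,\qquad\varphi=\cos(\kappa y)\,e^{-\Theta}.
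\]
The function $\Theta$ is even in $y$ and increasing in $|y|$. Also $\Theta\approx y^2/W^2$, since $\int_0^1\eta\cos^2(a\eta)\,d\eta\approx1$ uniformly in $a$. A direct computation gives $\partial_y^2\varphi=q\varphi$, where
\[
q=-\kappa^2+\frac{2\kappa y\sin(2\kappa y)-\cos^2(\kappa y)}{W^2}+\frac{y^2\cos^4(\kappa y)}{W^4}.
\]

Put $m=c\rho$, and define
\begin{gather*}
\cV=p^{-2}(q+\lambda),\qquad\lambda=(1-\sigma)(\Lambda^{-2}-1)c^2+\sigma c^2,\\
\Omega=X\Big(\Big\{r_1\leq s\leq\rho-\frac m{4B},\ |y|\leq2\Lambda^{1/2}W\Big\}\Big),\\
\zeta=\zeta_0\Big(\frac y{\Lambda^{1/2}W}\Big)\Big(1-\zeta_0\Big(\frac{4B(\rho-s)}m\Big)\Big).
\end{gather*}
On $\Omega$ we have $|y|/s\lesssim\Lambda^{-1/2}N^{-1}$, which gives the stated inclusion. For $s\leq3r_1$ we have $s=r$ and $cy=z$, so (a) holds.

To bound $\cV$, observe that on $\Omega$
\[
|q+\lambda|\lesssim\Lambda c/W\approx\Lambda^{12}/s .
\]
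For $s\leq\rho/2$ we have $p\approx1$. For $s\geq\rho/2$ we have $p\gtrsim c$, and so
\[
|\cV|\lesssim c^{-2}\Lambda^{12}\rho^{-1}\lesssim L^2\rho^{-1}=\rho^{-1+2/B}.
\]
In both cases $|\cV|\lesssim r^{-1+13/B}$.

\step{3}{Inverting the transverse operator}
In this step and the next, $r_1\leq s\leq\rho/2$. Call a function $a(s,y)$ \emph{tame} if for all $i,j$
\[
|(s\partial_s)^i(c^{-1}\partial_y)^ja|\leq C_{ij}\la y/W\ra^{C_{ij}} .
\]
The functions $\Theta$, $\cos(\kappa y)$ and $c\kappa^{-1}\sin(\kappa y)$ are tame. Here we use that $cW=1$ wherever $\kappa\neq c$.

Let $\cS$ be the class of functions $W^{-1/2}e^{-\Theta}a$, with $a$ tame and even in $y$. Since $\|\varphi\|_{L^2_y}^2\approx W$, the normalized mode $\phi=\varphi/\|\varphi\|_{L^2_y}$ belongs to $\cS$. If $f\in\cS$, then $\la f,\phi\ra_{L^2_y}$ is a tame function of $s$.

Put $\mathfrak h=sp^{-2}(-\partial_y^2+q)$, so that $\mathfrak h\phi=0$. We claim that
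\begin{equation}\label{inverse}
f\in\cS,\quad\la f,\phi\ra=0\qquad\Longrightarrow\qquad f=\mathfrak hF\ \text{ for some }F\in\Lambda^{-11}\cS,
\end{equation}
and that $F(s,\cdot)=0$ whenever $f(s,\cdot)=0$.

First note that if $a$ is tame, then the following three functions are tame on $y\geq0$:
\begin{equation}\label{three}
\frac1W\int_0^ya,\qquad\frac{e^{-2\Theta}}W\int_0^ya\,e^{2\Theta},\qquad\frac{e^{2\Theta}}W\int_y^\infty a\,e^{-2\Theta}.
\end{equation}
The size of the first two is controlled by the monotonicity of $\Theta$. In the third we use monotonicity up to the point $C(y+W)$, with $C$ large, and $\Theta\approx y^2/W^2$ beyond it. Each derivative of one of these expressions is a tame function plus tame multiples of expressions of the same kind.

Now consider the odd function
\[
\tilde\varphi=\frac{\sin(\kappa y)}\kappa\,e^\Theta-\varphi\int_0^y\frac{\eta\sin(2\kappa\eta)}{\kappa W^2}\,e^{2\Theta}\,d\eta .
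\]
It satisfies $\partial_y(\tilde\varphi/\varphi)=\varphi^{-2}$, so it is a second solution of $\partial_y^2\varphi=q\varphi$, with Wronskian $1$. By \eqref{three} it is $c^{-1}e^\Theta$ times a tame function. Variation of constants gives the solution
\[
F=\frac{p^2}s\Big(\varphi\int_0^y\tilde\varphi f+\tilde\varphi\int_y^\infty\varphi f\Big).
\]
It is even, because $\int_0^\infty\varphi f=0$. By \eqref{three} it lies in $\frac W{cs}\cS=\Lambda^{-11}\cS$. This proves \eqref{inverse}.

\step{4}{A travelling wave}
Let
\[
k(s)=(E-\lambda p^{-2})^{1/2},\qquad Z=p^{-1/2}\exp\Big(i\int_{r_1}^sk\Big).
\]
As $\lambda=O(c^2)$, the function $k$ is real and tame, with $k\approx1$ and $\int|k'|\,ds\lesssim1$. Conjugating by $Z$ and using \eqref{err}, we find
\[
sZ^{-1}(-\Delta+\cV-E)Z=\mathfrak h+\mathcal T+\mathcal R,
\]
where
\[
\mathcal T=-2ik\,s\partial_s-isk'-ik\frac s{r_1}\big(a_3\,y\partial_y+a_4\big).
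\]

The operator $\mathcal T$ preserves $\cS$, since $cW=1$ on the support of the $a_j$. The remainder $\mathcal R$ maps $\cS$ into $\Lambda^{-11}\cS$. Indeed, the term coming from $a_1$ carries the factor $y^2/r_1=\Lambda^{-11}(y/W)^2$, and each of its other terms gains $s^{-1}\leq\Lambda^{-11}$.

For a scalar function $\alpha(s)$, the relation $\la\partial_s\phi,\phi\ra=0$ gives
\[
\la\mathcal T(\alpha\phi),\phi\ra=-2ik\,s\,(\alpha'+\omega\alpha).
\]
Here $s\omega$ is tame. Moreover $\int|\omega|\,ds\lesssim1$, because the $a_j$ are supported in $[3r_1,4r_1]$.

Take $\alpha_0=\exp(-\int_{r_1}^s\omega)$, so that $|\alpha_0|\approx1$, and solve $\mathfrak hF_0=-\mathcal T(\alpha_0\phi)$ by \eqref{inverse}. For $F=\alpha_0\phi+F_0$, the error $f=(\mathfrak h+\mathcal T+\mathcal R)F$ belongs to $\Lambda^{-11}\cS$.

Suppose more generally that the error $f$ belongs to $\epsilon\cS$. Solve the ordinary differential equation
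\[
\la f+\mathcal T(\alpha\phi),\phi\ra=0,\qquad\alpha(r_1)=0 .
\]
The integration in $ds/s$ costs a factor $\log\rho\lesssim\Lambda$, so $\alpha\phi\in\epsilon\Lambda\cS$. Next solve $\mathfrak hF_1=-f-\mathcal T(\alpha\phi)$, and add $\alpha\phi+F_1$ to $F$. The new error is
\[
\mathcal R(\alpha\phi)+(\mathcal T+\mathcal R)F_1\in\epsilon\Lambda^{-10}\cS .
\]
Iterating, we obtain $F\in\alpha_0\phi+\Lambda^{-10}\cS$ such that $(-\Delta+\cV-E)(ZF)$ is negligible in $\Omega\cap\{s\leq\rho/2\}$.

On the end intervals $[r_1,3r_1]$ and $[\rho/4,\rho/2]$, the mode $\phi$ is independent of $s$ and $\mathcal E=0$. By induction, all the errors there are multiples of $\phi$, and all the correctors $F_0,F_1$ vanish. Consequently, on these two intervals,
\begin{equation}\label{ends}
ZF=\xi(s)\phi(y),\qquad|\xi|\approx1,\qquad\xi'/\xi=ik+O(s^{-1}).
\end{equation}
In particular, at any point of these intervals, the map from $A\in\mathbb C$ to the Cauchy data of $\operatorname{Re}(A\xi)$ is a real linear isomorphism. Both it and its inverse are uniformly bounded.

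\step{5}{The reflection}
For $s\geq\rho/4$ the variables separate exactly. With $r'=\rho-s$, the function $f(r')\phi(y)$ solves our equation precisely when
\[
f''+\frac{f'}{r'}+\Big(E-\frac{m^2}{r'^2}\Big)f=0 .
\]
We take the Bessel function $f=\rho^{1/2}J_m(\sqrt E\,r')$. Apply Lemma~\ref{l:ode} to $r'^{1/2}f$ on $[\rho/2,\infty)$. The large argument asymptotics of $J_m$ then show that the Cauchy data of $f$ at $r'=\rho/2$ have size $\approx1$.

By \eqref{ends} there is $A$, with $|A|\approx1$, such that $\operatorname{Re}(A\xi(s))$ and $f(\rho-s)$ have the same Cauchy data at $s=\rho/2$. By Lemma~\ref{l:ode} they differ negligibly in $C^1[\rho/4,\rho/2]$. We define $\Psi$ by patching $\operatorname{Re}(AZF)$ to $f\phi$, with a cutoff in $s$ on this interval.

There are two ways in which $\zeta$ can differ from $1$. Where $|y|\geq\Lambda^{1/2}W$ we have $\Theta\gtrsim\Lambda$, so $\Psi$ and $\nabla\Psi$ are negligible. Where $r'\leq m/(2B)$, the argument $x=\sqrt E\,r'$ is at most $m/2$, and
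\[
|J_m(x)|\leq\Big(\frac{ex}{2m}\Big)^m\leq\Big(\frac e4\Big)^m .
\]
This is negligible since $m\geq L$, and so is $J_m'=\frac12(J_{m-1}-J_{m+1})$.

Finally, \eqref{ends} on $[r_1,3r_1]$ gives the form of $\Psi$ required in (b), after multiplication by a moderate constant.
\end{proof}

\section{Proof of the mirror estimate}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{t:mirror}]
\step{1}{The potential}
Rotate the guide of Proposition~\ref{p:guide} through the angles $\theta_i$ of Proposition~\ref{p:gap}. This produces $\Omega_i$, $\zeta_i$, $\cV_i$ and $\Psi_i$, for $1\leq i\leq J\lesssim N$. The $\Omega_i$ are disjoint, and on them $x_2\gtrsim r/N$.

Let $\chi_0(r)$ be a cutoff supported in $(L,\frac52r_1)$ and equal to $1$ on $[2L,2r_1]$. Set
\[
U=\chi_0\,\frac v{r^2}+(1-\chi_0)\sum_{i=1}^J\zeta_i\Big(\cV_i-\frac b{x_2^2}\Big),
\]
where the sum is taken to be zero for $r<r_1$. This function vanishes near the axis $x_2=0$, so it defines a smooth axially symmetric potential on $\R^d$.

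We have $r^{-2}|v|\lesssim\Lambda^{13}/r$ by \eqref{hbounds}, and $x_2^{-2}\lesssim N^2/r^2\leq\Lambda^9/r$ on $\Omega_i$. Hence $|U|\leq r^{-1+14/B}$ for large $L$.

By \eqref{well} and Proposition~\ref{p:guide}(a), we have $U+bx_2^{-2}=\cV_i$ wherever $\zeta_i=1$. Let $e_i(\theta)$ be the function $\zeta_0(\Lambda^{-1/2}z)e^{-z^2/2}$, with $z=\Lambda N(\theta-\theta_i)$, normalized in $L^2(0,\pi)$. A moderate multiple $u_i$ of $\zeta_i\Psi_i$ then satisfies
\begin{equation}\label{ui}
(H-E)u_i\ \text{ is negligible for }r\geq r_1,\qquad r^{1/2}u_i=\psi(r)e_i(\theta)\ \text{ for }r_1\leq r\leq2r_1 .
\end{equation}

\step{2}{The solution in the ball}
Assume $\|f\|=1$, and let $w=(H^R-E)^{-1}f$. By \eqref{nonres} its norm is moderate. The function $\bw=r^{1/2}w$ is smooth in $r\in[2L,2r_1]$, with values in the domain of $h_0$, and solves $\cL\bw=0$.

Differentiate this equation $n$ times and divide by $r^2$. By \eqref{hbounds},
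\[
\big(-\partial_r^2+r^{-2}h_0\big)\partial_r^n\bw=\sum_{a\leq n+1}O(1)\,\partial_r^a\bw .
\]
Pair this with $\chi^2\partial_r^n\bw$, for a radial cutoff $\chi$, and use $h_0\geq0$. Induction on $n$ gives
\begin{equation}\label{radial}
\|\partial_r^n\bw\|_{L^2([3L,\frac32r_1]\times(0,\pi))}\lesssim_n\|w\| .
\end{equation}
Take $\Pi$ from Proposition~\ref{p:proj}. Then $\cL\Pi\bw=[\cL,\Pi]\bw$ is negligible in $L^2$ on this interval.

\step{3}{Matching at the inner end}
On $[2L,6L]$ the operator $h$ is constant and $\Pi=P$. The function $\bw^\perp=(1-P)\bw$ solves
\[
\partial_r^2\bw^\perp=\big(r^{-2}(h-\tfrac14)-E\big)\bw^\perp .
\]
The operator on the right is at least $1$ on the range of $1-P$, since $h\geq N^2\geq\Lambda^2L^2$ there. Thus for every cutoff $\chi$ supported in this interval,
\[
\|\chi\partial_r\bw^\perp\|+\|\chi\bw^\perp\|\lesssim\|\chi'\bw^\perp\| .
\]
Using nested cutoffs, we gain a factor $L^{-1}$ as many times as we wish. Hence $\bw^\perp$ and $\partial_r\bw^\perp$ are negligible in $L^2$ on $[3L,5L]$.

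\step{4}{Matching at the outer end}
On $[r_1,2r_1]$ we have $h=h_0+v_1$ and $\Pi=P$. The $e_i$ are orthonormal. By \eqref{well}, the function $(h-\mu)e_i$ is negligible for $\mu=N^2(1-\Lambda^2)$. It follows that $(1-P)e_i$ is negligible. Since $P$ has rank exactly $J$, it differs negligibly in norm from the projection onto the span of the $e_i$.

Put $w_i(r)=\la\bw(r),e_i\ra$. Both $w_i$ and $\psi$ solve
\[
\partial_r^2\psi+\big(E-r^{-2}(\mu-\tfrac14)\big)\psi=0
\]
up to negligible errors. In particular the Cauchy data of $w_i$ are moderate.

Apply Green's formula to $w$ and $u_i$ in $\{r>r_1\}$. The support of $u_i$ stays away from the axis and from $\{r=R\}$, so the only boundary term is at $r=r_1$. By \eqref{ui} we conclude that
\[
w_i(r_1)\psi'(r_1)-w_i'(r_1)\psi(r_1)\quad\text{is negligible.}
\]

The vector $(\psi(r_1),\psi'(r_1))$ is real and has unit length. Hence there is a moderate constant $A_i$ such that $w_i-A_i\psi$ has negligible Cauchy data. By Lemma~\ref{l:ode} it is negligible in $C^1[r_1,2r_1]$. Combined with \eqref{radial}, this shows that
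\[
\mathbf d=P\bw-\psi\sum_iA_ie_i
\]
and $\partial_r\mathbf d$ are negligible in $L^2$ on $[r_1,\frac32r_1]$.

\step{5}{Conclusion}
Let $\chi_1(r)$ and $\chi_2(r)$ decrease from $1$ to $0$ on $[3L,5L]$ and on $[r_1,\frac32r_1]$ respectively. Define $u$ by
\[
r^{1/2}u=\chi_1\bw+(\chi_2-\chi_1)\Pi\bw+(1-\chi_2)\,r^{1/2}\sum_iA_iu_i .
\]
It belongs to $\mathcal H_Y\cap H^2(\R^d)$ and is supported in $\{|x|\leq\rho\}$. Moreover,
\[
\begin{split}
r^{1/2}\big((H-E)u-f\big)={}&(\chi_2-\chi_1)r^{-2}[\cL,\Pi]\bw+(1-\chi_2)r^{1/2}\sum_iA_i(H-E)u_i\\
&-[\partial_r^2,\chi_1]\bw^\perp-[\partial_r^2,\chi_2]\mathbf d .
\end{split}
\]
All four terms are negligible by the preceding steps. We first fix the number of iterations in terms of $B$ and $\nu$, and then take $L$ large. This gives the second bound in \eqref{mirror-est}.

Finally, $u$ lies in the domain of $H^R$. Therefore \eqref{nonres} yields $\|u\|\leq R^B\|(H-E)u\|\leq2R^B$, which is the first bound.
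\end{proof}

\end{document}
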